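\documentclass[english]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\def\q{\mathbb Q}\def\z{\mathbb Z}\def\r{\mathbb R}\def\C{\mathbb C}
\def\f{\mathbb F}\def\g{\mathbb G}
\def\qbar{\overline{\mathbb Q}}\def\Fbar{\overline F}\def\Ht{\tilde H}
\def\A{\mathcal A}\def\D{\mathcal D}\def\I{\mathcal I}\def\cL{\mathcal L}
\def\cO{\mathcal O}\def\cP{\mathcal P}\def\Q{\mathcal Q}\def\V{\mathcal V}
\def\gA{\mathfrak A}\def\gS{\mathfrak S}\def\gE{\mathfrak E}
\def\ga{\mathfrak a}\def\gf{\mathfrak f}\def\gh{\mathfrak h}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\Res}{Res}
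\DeclareMathOperator{\Spf}{Spf}\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\sy}{sym}\DeclareMathOperator{\Fr}{Fr}

\title{The monodromy representations of Abelian varieties in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every prime $p$ we determine which connected $\q_\ell$-groups, and which representations of them, arise from Abelian varieties over finitely generated fields of characteristic $p$. The answer includes the multiplicities, the $\q_\ell$-structure, the center and the endomorphism algebra. We apply it to symmetric powers of $\SL(2)$, and we find the smallest dimension in which each exceptional group occurs.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $Y$ be an Abelian variety over a finitely generated field $F$, and let $\ell$ be a prime different from the characteristic. The absolute Galois group of $F$ acts on the rational Tate module $V_\ell Y$, and the Zariski closure of its image is the monodromy group $G_{Y,\ell}$. We write $G_{Y,\ell}^\circ$ for its neutral component and $G_{Y,\ell}^{der}$ for the derived group of the latter. We will constantly use two results, which in positive characteristic are due to Tate, Zarhin and Mori (cf. \cite{mori}):
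\begin{itemize}
\item $G_{Y,\ell}^\circ$ is reductive.
\item Its centralizer in $\End(V_\ell Y)$ is $\q_\ell\otimes\End^0(Y_{\Fbar})$.
\end{itemize}
Zarhin \cite{zarhin} conjectured that the simple factors of $G_{Y,\ell}^{der}$ are classical and act through minuscule weights. This is true in characteristic $0$ by \cite{pink}, and in dimension at most $4$ by \cite{broe}. In general it is false. The main theorem of B\"ultel's paper \cite{further} provides, in every characteristic $p>2$, an Abelian $6$-fold for which $G_{Y,\ell}^\circ$ is a form of $\g_m\times\SO(3)^2$, each of the two three-dimensional representations occurring twice. Earlier he had shown that every representation of every semisimple group is contained in the Tate module of some Abelian variety, whose monodromy group covers the given group \cite{habil}.

Behind these examples lies a question of Pink, recorded in the introduction of \cite{habil}, which asks for criteria for a group and a representation to arise from an Abelian variety in characteristic $p$. The multiplicities are an essential part of the problem. For instance, loc.\ cit.\ obtains the representation $\sy^3\oplus\sy^3$ of $\SL(2)$ and leaves the case of $\sy^3$ open. The purpose of this note is to give a necessary and sufficient criterion for the neutral component.

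Fix any prime $p$ and put $k=\overline\f_p$, $W=W(k)$ and $L=W[\frac1p]$, with Frobenius $\sigma$. For an Abelian variety $A$ over $k$ let $(N(A),\varphi)$ be the dual of the isocrystal $H^1_{cris}(A/W)[\frac1p]$. Its slopes lie in $[-1,0]$. We regard $\End^0(A)^\times$ as an algebraic group over $\q$. Its center contains the Frobenius torus $T_A$, the Zariski closure of the group generated by a sufficiently divisible power of a Frobenius endomorphism.

Let $H\subset\End^0(A)^\times$ be a connected semisimple $\q$-subgroup, with simply connected cover $\Ht$. We call the pair $(A,H)$ \emph{admissible} if $H(\r)$ is compact and there is an element $b\in\Ht(L)$ such that:
\begin{itemize}
\item[(A1)] The slopes of $b\varphi$ on $N(A)$ lie in $[-1,0]$.
\item[(A2)] The Newton cocharacter of $b$ is non-trivial in every $\q$-simple factor of $\Ht$.
\end{itemize}
These conditions involve only Honda--Tate theory and Kottwitz's classification of isocrystals with additional structure. We say that $Y$ \emph{is of type $(A,H)$ at $\ell$} if some isomorphism $V_\ell Y\cong V_\ell A$ carries $G_{Y,\ell}^\circ$ onto $(H\cdot T_A)_{\q_\ell}$, and $\End^0(Y_{\Fbar})$ is isomorphic to the centralizer of $H$ in $\End^0(A)$.

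\begin{thm}\label{main}
Let $p$ be any prime.
\begin{itemize}
\item[(a)] For every admissible pair $(A,H)$ there is an Abelian variety over a finitely generated extension of $\f_p$ which is of type $(A,H)$ at every $\ell\neq p$.
\item[(b)] Let $Y$ be an Abelian variety over a finitely generated extension of $\f_p$, and let $S$ be a finite set of primes different from $p$. Then there is an admissible pair $(A,H)$ such that $Y$ is of type $(A,H)$ at every $\ell\in S$.
\end{itemize}
In particular, for each $\ell\neq p$ the pairs $(G_{Y,\ell}^\circ,V_\ell Y)$ in characteristic $p$ are exactly the pairs $((H\cdot T_A)_{\q_\ell},V_\ell A)$ with $(A,H)$ admissible.
\end{thm}

The main theorem of \cite{further} is the case $r=d=m=2$, $p>2$ of the following consequence. The case $r=d=3$, $m=1$ gives a $6$-fold with real multiplication which answers the question about $\sy^3$.

\begin{cor}\label{sym}
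Let $r,d,m\geq1$, and let $\sy^d_i$ be the $d$th symmetric power of the standard representation of the $i$th factor of $\SL(2)^r$. The following are equivalent:
\begin{itemize}
\item[(i)] There is an Abelian variety $Y$ in characteristic $p$ such that $\qbar_\ell\otimes V_\ell Y\cong\bigoplus_{i=1}^r(\sy^d_i)^{\oplus m}$, with $G_{Y,\ell}^{der}$ acting as the image of $\SL(2)^r$.
\item[(ii)] $d\leq r$ and $m(d+1)$ is even.
\end{itemize}
If they hold, one can choose $Y$ such that $G_{Y,\ell}^\circ=\g_m\cdot G_{Y,\ell}^{der}$ and (i) hold for all $\ell\neq p$.
\end{cor}

\begin{cor}\label{exceptional}
In every characteristic $p>0$, the smallest dimension of an Abelian variety $Y$ for which $G_{Y,\ell}^{der}$ is absolutely almost simple of type $G_2$, $F_4$, $E_6$, $E_7$ or $E_8$ is $7$, $26$, $27$, $28$ or $248$, respectively.
\end{cor}

Other examples of non-minuscule monodromy come from work of Katz \cite[Chapter 9]{katz} and of Oort and van der Put \cite{oort}; see \cite{cadoret} and \cite{further}. Slopes are used to exclude representations in \cite{lam} and \cite{broe}. Jiang and Shankar \cite{jiang} conjecture that the monodromy group of a family through a supersingular point $A$ is defined over $\q$ inside $\End^0(A)^\times$, and common rational forms of monodromy groups are studied in \cite{chin} and \cite{hui}.

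Section \ref{first} proves part (a). As in \cite{habil}, we deform $A$ over a power series ring and descend to a finitely generated subring. The difficulty is to bound the monodromy from above. We show that our deformations extend along projective Deligne--Lusztig varieties on which Hasse invariants vanish, and then count sections. Such counts are a classical tool for algebraization, cf. \cite{hartshorne}, \cite{bost} and \cite{raum}.

Section \ref{second} proves part (b). The local forms of $H$ are dictated by $Y$, and gluing them requires a product formula of the kind conjectured by Drinfeld \cite[Conjecture E.8.1]{drinfeld}. We prove as much of this formula as affects the multiplicities, and remove the remaining obstruction at auxiliary primes. This is why $S$ is finite: we do not prove that a single pair serves for all $\ell$ in (b). Nor do we consider the group of components. Section \ref{examples} derives the corollaries.

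\section{First implication}\label{first}

Fix an admissible pair $(A,H)$ with $H\neq1$, and put $N=N(A)$. Since $H(\r)$ is compact and the ample cone is open and convex, $A$ has an $H$-invariant polarization, which we fix. For the Newton cocharacter we refer to \cite{isoc}, and for buildings to \cite{BT} and \cite{tits}. We let a cocharacter $\mu$, evaluated at $p$, act on an apartment as the translation by $\mu$.

\subsection{Some Bruhat--Tits theory}

\begin{lem}\label{axis}
Let $b\in\Ht(L)$ have Newton cocharacter $\nu$. Then $b\sigma$ stabilizes an apartment of the building of $\Ht_L$ whose torus contains $\nu$, and $b\sigma(x)=x+\nu$ for some interior point $x$ of one of its alcoves.
\end{lem}
\begin{proof}
The centralizer $M$ of $\nu$ is a Levi subgroup on which $b\sigma$ defines a $\q_p$-structure. Hence $b\sigma$ stabilizes an apartment of $M$ and an alcove in it. On the corresponding apartment of $\Ht_L$ some power $(b\sigma)^m$ is the translation by $m\nu$. Averaging gives a point $x$ above the barycenter of that alcove with $b\sigma(x)=x+\nu$. The walls parallel to $\nu$ are the walls of $M$, so a general point of $x+\r\nu$ lies on no wall.
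\end{proof}

Fix a $\sigma$-stable open alcove $\ga$ in a $\sigma$-stable apartment, and let $I$ be its Iwahori subgroup. For a simple reflection $s_j$ put $P_j=I\cup Is_jI$. We write $\I$ and $\cP_j$ for the associated smooth connected group schemes. For any parahoric $P\supset I$, the scheme $\I$ is the dilatation of $\cP$ along the inverse image in $\cP_k$ of a Borel subgroup of the reductive quotient. In particular $p\Lie\cP\subset\Lie\I$, and points of $\cP$ in a flat $W$-algebra which are trivial modulo $p$ belong to $\I$. For $P=P_j$ this inverse image is a smooth irreducible divisor $\D_j\subset\cP_{j,k}$, and $\Lie\cP_j/\Lie\I\cong k$.

\begin{lem}\label{coxeter}
After replacing $A$ by a power, there are distinct simple reflections $s_1,\dots,s_n$, a lift $c\in\Ht(L)$ of $s_1\cdots s_n$, a point $x\in\ga$ and a lattice $\Lambda\subset N$ with the following properties. Call a $\q_p$-simple factor of $\Ht$ a \emph{block} if it contains one of the $s_j$.
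\begin{itemize}
\item[(i)] Every $\q$-simple factor contains a block. Every $\sigma$-orbit of simple reflections of a block contains exactly one of the $s_j$.
\item[(ii)] The Newton cocharacter $\nu$ of $c$ is non-trivial in every block, and $c\sigma(x)=x+\nu$.
\item[(iii)] The stabilizer of $\Lambda$ in $\Ht(L)$ is $I$. If $\beta$ is the matrix of $b_1\cdots b_n\varphi$ in a basis of $\Lambda$, then the entries of $p\beta$ and $\beta^{-1}$ are regular functions of $(b_j)\in\prod_j\cP_j$.
\end{itemize}
One can also achieve that every $\q$-simple factor contains only one block.
\end{lem}
\begin{proof}
Call an element $w$ of the affine Weyl group good if it has a lift satisfying (A1) and (A2) such that $w\sigma$ translates a point of $\ga$ by the Newton cocharacter. By lemma \ref{axis}, every element satisfying (A1) and (A2) is $\sigma$-conjugate to such a lift. For good $w$ the length of $(w\sigma)^m\sigma^{-m}$ is $m$ times the length of $w$, as one sees by counting the walls between $x$ and $x+m\nu$. Choose a good $w$ of minimal length, with a rational point $x$, and put $\Phi=w\varphi$.

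We first construct $\Lambda$. Choose a totally ramified extension $K'/\q_p$, with uniformizer $\varpi$ and sufficiently divisible degree $e$, such that $\Ht$ splits over $L'=L\otimes K'$ and $x$ is a vertex of the building over $L'$. Its stabilizer $P_x\subset\Ht(L')$ is a maximal bounded subgroup. Let $\nu'$ be the slope cocharacter of $\Phi$ on $N$. It is the sum of $\nu$ and the slope cocharacter of $\varphi$, and the latter commutes with $\Ht$. Hence $\Phi'=(e\nu')(\varpi)^{-1}\Phi$ has slope zero on $N\otimes L'$ and normalizes $P_x$.

Start with a $P_x$-stable $\cO_{L'}$-lattice which is graded by the slopes of $\varphi$, and let $\Lambda$ be the sum of its translates under all powers of $\Phi'$. This is a lattice, stable under $P_x$ and $\Phi'^{\pm1}$. It is graded by $\nu'$, because $P_x$ contains $(e\nu)(\cO_{L'}^\times)$. So (A1) gives
$$\Lambda\subset\Phi\Lambda=(e\nu')(\varpi)\Lambda\subset p^{-1}\Lambda.$$
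The stabilizer of $\Lambda$ in $\Ht(L)$ is $P_x\cap\Ht(L)=I$. We replace $A$ by $A^e$, whose isocrystal is $N\otimes L'$. For a reduced word for $w$, the matrices in (iii) are now integral at all $W$-points above a dense open subset of the special fiber. Hence (iii) holds for this word, and for all its subwords.

By (A2), every $\q$-simple factor has a $\q_p$-simple factor in which the word meets all $\sigma$-orbits. Indeed, if an orbit is missed, the corresponding component of $w$ lies in a finite $\sigma$-stable group. So there is a subword $c=s_1\cdots s_n$ satisfying (i), with one block in each $\q$-simple factor. It satisfies (A1) by (iii).

We claim that $c\sigma$ has no fixed point in the apartment of any block. To check this we may assume that there is only one block. Let $\alpha_j$ be the signed distance from the wall of $s_j$, so that
$$|s_jy-o|^2-|y-o|^2=4\alpha_j(o)\alpha_j(y).$$
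Suppose $c\sigma(y)=y$ and put $y_j=s_{j+1}\cdots s_n\sigma(y)$. Summation gives $\sum_j\alpha_j(o)\alpha_j(y_j)=0$ for all $\sigma$-fixed points $o$. On these points the $\alpha_j$ are multiples of the barycentric coordinates of the simplex $\ga^\sigma$, so they are linearly independent. Thus all $\alpha_j(y_j)$ vanish. Then $y_j=y=\sigma(y)$ is a $\sigma$-fixed point all of whose barycentric coordinates vanish, which is absurd.

Hence $c$ satisfies (A2), and is $\sigma$-conjugate to a lift of a good element $w'$. The growth rate of the length of powers is invariant under conjugation, being a growth rate of gallery distances. So $w'$ has length at most $n$, and minimality forces $w=c$.
\end{proof}

From now on we use only (i)--(iii). We number the blocks, and write $n_i$ for the number of the $s_j$ in the $i$th block. The next lemma is a familiar property of such elements, cf. \cite{GHKR}.

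\begin{lem}\label{orbit}
Let $\Omega\supset k$ be algebraically closed and $I_\Omega=\I(W(\Omega))$. Every element of $I_\Omega cI_\Omega$ is $\sigma$-conjugate to $c$ under $I_\Omega$. The same holds in each block separately.
\end{lem}
\begin{proof}
It suffices to treat $uc$ with $u\in I_\Omega$. Let $\Phi$ denote conjugation by $c\sigma$, and let $I_r=I_r^+I_r^0I_r^-$ be the Moy--Prasad subgroups at $x$, decomposed according to the sign of the roots on $\nu$. By (ii), $\Phi$ contracts $I_r^+$ and preserves $I_r^0$, while $\Phi^{-1}$ contracts $I_r^-$. So every element of one of these three groups has the form $h^{-1}\Phi(h)$ with $h$ and $\Phi(h)$ in the same group. For $I_r^\pm$ this follows from a convergent product, and for $I_r^0$ from Lang's theorem. Since $I_r/I_{r+}$ is commutative, an element $uc$ with $u\in I_r$ is $\sigma$-conjugate under $I_r$ to one with $u\in I_{r+}$. Now pass to the limit. The last assertion follows by projection.
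\end{proof}

\subsection{Deformations}

By a \emph{base} we mean a ring $\gS=\gA[[u]]$, where $u$ is a finite set of variables and $\gA$ is the $p$-adic completion of a smooth $W$-algebra. It is equipped with a Frobenius lift $\sigma$ which preserves $\gA$ and raises the variables to their $p$th powers. We put $\gS^\natural=\gA[\frac1p][[u]]$, and call $\gS$ \emph{local} if $\gA=W$. A morphism of bases is a homomorphism of $W$-algebras which respects the ideals $(u)$. It need not commute with $\sigma$. By (iii),
\begin{equation}\label{stab}
\I(\gS)=\{g\in\Ht(\gS[\tfrac1p])\mid g(\Lambda\otimes\gS)=\Lambda\otimes\gS\}.
\end{equation}
Indeed, this can be tested over $W(\Omega)$ for the geometric generic points $\Omega$ of $\gS/p$, and there the stabilizer contains $I_\Omega$ and no simple reflection.

A \emph{family} over $\gS$ consists of $\theta\in\Ht(\gS^\natural)$ and $b_j\in\cP_j(\gS)$ such that
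$$b:=b_1\cdots b_n=\theta^{-1}\sigma(\theta).$$
Given the $b_j$ and an element $g\in\Ht(\gA[\frac1p])$ with $b\equiv g^{-1}\sigma(g)\bmod(u)$, there is a unique such $\theta$ with $\theta\equiv g$. This is Dwork's trick: $\theta$ is the $(u)$-adic limit of $\sigma^m(g)B_m^{-1}$, where $B_m=b\sigma(b)\cdots\sigma^{m-1}(b)$. For $i_0,\dots,i_{n-1}\in\I(\gS)$ and $i_n=\sigma(i_0)$, the family $(\theta i_0,i_{j-1}^{-1}b_ji_j)$ is called \emph{equivalent} to the given one.

\begin{lem}\label{pull}
Let $a:\gS\to\gS'$ be a morphism and $(\theta,b_j)$ a family over $\gS$. Then $\eta=(a\sigma\theta)^{-1}(\sigma a\theta)$ lies in $\I(\gS')$. Consequently $a(\theta)$ and $a(b_1),\dots,a(b_{n-1}),a(b_n)\eta$ form a family over $\gS'$, which we call the pull-back.
\end{lem}
\begin{proof}
The maps $f=a\sigma$ and $f'=\sigma a$ agree modulo $p$, so $f\sigma^j$ and $f'\sigma^j$ agree modulo $p^{j+1}$. As $B_m=\theta^{-1}\sigma^m(\theta)$, the elements $f(B_m)f'(B_m)^{-1}$ converge $p$-adically to $\eta$ modulo every power of $(u)$. The matrix of the $m$th element is $E_0$, where $E_m=1$ and
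$$E_j=f(\sigma^j\beta)\,E_{j+1}\,f'(\sigma^j\beta)^{-1}.$$
Since $p\beta$ and $\beta^{-1}$ are integral, descending induction shows that $p^{-j}(E_j-1)$ is integral. Thus $E_0$ is integral, and by symmetry so is its inverse. Now apply \eqref{stab}.
\end{proof}

To a family we attach the module
$$M=\sigma(\theta)(\varphi\Lambda\otimes\gS)\subset N\otimes_L\gS^\natural.$$
By (iii), the span of $(\varphi\otimes\sigma)M$ lies between $M$ and $p^{-1}M$. We check that the trivial connection preserves $M$. The matrix $C$ of $\theta^{-1}d\theta$ satisfies
$$C=T(C)-d\beta\cdot\beta^{-1},\qquad T(C):=\beta\,\sigma^*(C)\,\beta^{-1}.$$
On differentials $\sigma^*$ is divisible by $p$. So $T$ preserves integrality, and $T^m(C)$ tends to zero modulo every power of $(u)$, because the $B_m^{\pm1}$ are bounded there. Hence $pC$ is integral, and so is $\sigma^*(C)$, which is the connection matrix of $M$. The connection is quasi-nilpotent: Frobenius and Verschiebung exhibit $M/p$ as an extension of two subquotients of $\sigma^*(M/p)$, whose $p$-curvature vanishes.

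By de Jong's theorem \cite[Main Theorem 1]{dejong}, Dieudonn\'e crystals are equivalent to $p$-divisible groups over formally smooth formal $k$-schemes whose reduction is of finite type. So $M$ defines a $p$-divisible group over $\Spf\gS/p$, with a quasi-isogeny to $A[p^\infty]$ over $\gA/p$. Modifying $A$ by this quasi-isogeny and applying the Serre--Tate theorem, we obtain a formal Abelian scheme $Y_\theta$ over $\Spf\gS/p$, together with identifications $T_\ell Y_\theta=T_\ell A$ for $\ell\neq p$. A fixed $p$-power multiple of the polarization of $A$ extends to all $Y_\theta$, because $\Ht$ preserves its pairing. Over a local base $Y_\theta$ is therefore an Abelian scheme. The construction is invariant under equivalence, and it commutes with pull-back, since $\I$ stabilizes $\varphi\Lambda$.

We write $t_j$ for a local equation of $b_j^{-1}(\D_j)$ in $\gS/p$. Up to units, it is invariant under equivalence and compatible with pull-back.

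The \emph{center} of a family over a local base is the point $\theta(0)I$ of
$$Z=\{gI\in\Ht(L)/I\mid g^{-1}\sigma(g)\in P_1\cdots P_n\}.$$
We call such a family \emph{versal} if $\bigoplus_j\Lie\cP_j$ is generated by the partial derivatives $(b_j^{-1}\partial b_j)_j$ at $u=0$ together with the vectors
\begin{equation}\label{trivial}
(X_j-\Ad(b_j(0))^{-1}X_{j-1})_j,\qquad X_0,\dots,X_{n-1}\in\Lie\I,\quad X_n=0.
\end{equation}
Choose $v_j\in\cP_j(W[[t]])$ transversal to $\D_j$, with $v_j(0)=1$. If $g^{-1}\sigma(g)=b_1^0\cdots b_n^0$, the elements $v_j(t_j)b_j^0$ define a family over $W[[t_1,\dots,t_n]]$ with center $gI$. It is versal, as one sees by solving for the components in the order $j=n,\dots,1$. For $g=b_j^0=1$ we denote it by $\theta_0$, and we put $R=k[[t_1,\dots,t_n]]$.

\begin{lem}\label{versal}
Every family over a local base is equivalent to a pull-back of any versal family with the same center.
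\end{lem}
\begin{proof}
Modulo $(u)$ the two families are equivalent, because $P_j$ meets the group generated by $P_{j+1},\dots,P_n$ in $I$. Suppose that a morphism $a$ and an equivalence make the $b_j$ agree modulo $(u)^r$, where $r\geq1$. The discrepancy modulo $(u)^{r+1}$ lies in $\bigoplus_j\Lie\cP_j\otimes(u)^r/(u)^{r+1}$. If we change $a$ and the $i_j$ by terms in $(u)^r$, then $a\sigma$, $\sigma a$, $\eta$ and $\sigma(i_0)$ do not change modulo $(u)^{r+1}$. Versality therefore says that such a change removes the discrepancy. In the limit the $b_j$ and $\theta(0)$ agree, and they determine $\theta$.
\end{proof}

Fix $\ell\neq p$, and let $K_0\subset\GL(T_\ell A)$ be the principal congruence subgroup of level $\ell^2$. For an open subgroup $K\subset K_0$ let $\A_K$ be the moduli scheme over $k$ of Abelian varieties with level $K$ structure and a polarization of the degree fixed above. It is quasi-projective, and the determinant $\omega$ of the Hodge bundle is ample \cite[Chapitre IX]{mori}.

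\begin{lem}\label{dimension}
The Zariski closure of the image of $\operatorname{Spec}R$ in $\A_{K_0}$ has dimension at least $n$.
\end{lem}
\begin{proof}
It suffices to show that $R$ is finite over the completed local ring of $\A_{K_0}$. If not, $Y_{\theta_0}$ is constant along a non-constant arc $R\to k[[u]]$. Lift the arc to a morphism of bases and let $\theta$ be the pull-back. Its module $M$ is generated by horizontal sections, so $\sigma(\theta)$ stabilizes $\varphi\Lambda\otimes W[[u]]$.

Embed $W[[u]]$ equivariantly into $W(\Omega)$, with $\Omega$ an algebraic closure of $k((u))$. The image of $\sigma(\theta)$ in $H(W(\Omega)[\frac1p])$ normalizes the stabilizer $I_\Omega$ of $\varphi\Lambda$. Hence so do $\sigma^2(\theta)$ and $\sigma(b)$. As $\Ht$ is simply connected, $b\in I_\Omega$. The $s_j$ are distinct, so all $b_j$ lie in $I_\Omega$. Thus all $t_j$ vanish on the arc, a contradiction.
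\end{proof}

\subsection{On Deligne--Lusztig varieties and Hasse invariants}

In this subsection and the next we assume that $n_i\geq2$ for every block.

Let $\tau$ consist of one index $\tau_i$ from each block. The $\sigma$-orbits of the $s_j$ with $j\notin\tau$ define a parahoric group scheme $\cP$ over $\z_p$. Put $\Q_j=\I$ for $j\in\tau$ and $\Q_j=\cP_j$ otherwise, and consider
$$U_\tau=\{(g,q_1,\dots,q_n)\in\cP_k\times\textstyle\prod_j\Q_{j,k}\mid g^{-1}\sigma(g)=q_1\cdots q_n\}.$$
By Lang's theorem this is finite \'etale over $\prod_j\Q_{j,k}$. The Schubert variety of a product of distinct simple reflections equals its Bott--Samelson resolution. Therefore $g\mapsto gI$ maps $U_\tau$ smoothly onto a smooth projective variety $D_\tau$, the closure of a Deligne--Lusztig variety (cf. \cite[9.10]{DL}). It is a product over the blocks of varieties of pure dimension $n_i-1$. By Lang's theorem again, a point of $Z$ lies in $\Ht(\q_p)D_\tau$ if and only if the $t_j$ with $j\in\tau$ vanish there.

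Lift $U_\tau$ to a finite \'etale algebra $\gA$ over the $p$-adic completion of $\prod_j\Q_j$. Choose a Frobenius lift, and lift $g$ to $\cP(\gA)$. Then $g^{-1}\sigma(g)=q_1\cdots q_n\epsilon$, where $\epsilon\in\cP(\gA)$ is trivial modulo $p$ and so lies in $\I(\gA)$. Put $b_j=v_j(t_j)q_j$ for $j\in\tau$ and $b_j=q_j$ otherwise, and multiply $b_n$ on the right by $\epsilon$. This gives a family $\theta_\tau$ over $\gA[[t_j:j\in\tau]]$. By a \emph{chart of type $\tau$} we mean the restriction of $h\theta_\tau$ to a connected component of $U_\tau$, for some $h\in\Ht(\q_p)$.

\begin{lem}\label{chart}
The completion of a chart at any closed point is versal. The $t_j$ which vanish at that point are part of a regular system of parameters.
\end{lem}
\begin{proof}
The second assertion is clear from the construction. The derivatives of the $q_j$ and of the $v_j$ generate $\bigoplus_j\Lie\cP_j$. It remains to consider the factor $\epsilon\eta$ of $b_n$, where $\eta$ comes from the pull-back to the completion. Its derivatives with respect to the $t_j$, $j\in\tau$, vanish at the origin. Where these $t_j$ vanish, it is trivial modulo $p$ in $\cP$. So it contributes vectors $(0,\dots,0,X)$ with $X\in p\Lie\cP$. These have the form \eqref{trivial}, because $p\Lie\cP$ is contained in $\Lie\I$ and stable under all $\Ad(b_j(0))$.
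\end{proof}

Projecting a family to the $i$th block gives another family. We denote its Abelian scheme by $Y_i$, and the corresponding line bundle by $\omega_i$. The de Rham cohomology of $Y_i$, with its Hodge and conjugate filtrations, is read off from the reductions of $p\beta$ and $\beta^{-1}$ for the projected family. So it is the pull-back of an $F$-zip on the smooth variety $\prod\cP_{j,k}$, the product being taken over the block. By lemma \ref{orbit}, this $F$-zip has constant isomorphism class away from the $\D_j$.

We use the following case of a theorem of Goldring and Koskivirta \cite[Theorem I.1.1]{GK}, which holds for every $p$. In the stack of $F$-zips with two-step filtrations, the reduced closure of any isomorphism class carries a section of a positive power of $\omega$ whose non-vanishing locus is exactly that class. We obtain sections $h_i$ of $\omega_i^e$, for a common $e>0$, which are compatible with equivalence and pull-back. In every family
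\begin{equation}\label{hasse}
h_i=\text{unit}\cdot\prod_{j\text{ in block }i}t_j^{a_j},
\end{equation}
with integers $a_j\geq0$ that do not depend on the family.

\begin{lem}\label{degree}
The line bundles $\omega$ and $\omega_i$ descend from the charts to $hD_\tau$. On each connected component, $\omega_i$ has positive degree with respect to any ample class. Every block contains an index $j$ with $a_j>0$.
\end{lem}
\begin{proof}
The moduli maps on $U_\tau$ are constant on the fibers of the smooth surjection to $D_\tau$, so they descend. At $gI$ the Dieudonn\'e module of $Y_i$ is $\varphi(g_i\Lambda)$, where $g_i$ is the component of $g$ in the block. An isomorphism between two polarized fibers induces a self-quasi-isogeny of $A$ which preserves the polarization and has bounded denominator. There are only finitely many of these. Since $\Lambda$ has stabilizer $I$ and $n_i\geq2$, the moduli map of $Y_i$ is non-constant on each component. This proves the assertion on the degree. If all $a_j$ in the block vanished, $h_i$ would trivialize $\omega_i^e$ on $D_\tau$.
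\end{proof}

\subsection{Algebraization}

Let $\Gamma\subset\Ht(\q)$ consist of the elements which act on $A$ through $\End(A)[\frac1p]^\times$ and on $T_\ell A$ through $K_0$. Since $\Ht(\r)$ is compact, $\Gamma$ is cocompact in $\Ht(\q_p)$.

Suppose that $K$ contains the image of $\Gamma$. Then $\theta$ and $\gamma\theta$ define the same map to $\A_K$ for $\gamma\in\Gamma$. A section $f\in H^0(\A_K,\omega^\kappa)$ has an order of vanishing at each $z\in Z$, computed in any versal family with center $z$. This is well defined by lemma \ref{versal}, and it is $\Gamma$-invariant.

\begin{prop}\label{sturm}
There are a finite set $Z_0\subset Z$ and a constant $C$, both independent of $K$, $\kappa\geq1$ and $f$, with the following property. If $f$ is non-zero on $\theta_0$, then its order at some point of $Z_0$ is at most $C\kappa$.
\end{prop}
\begin{proof}
We use only the types $\tau$ with $a_j>0$ for all $j\in\tau$. Modulo $\Gamma$ there are finitely many connected components of varieties $hD_\tau$. On each of a set of representatives choose a very ample class and a point, and let $Z_0$ consist of these points.

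On a chart of type $\tau$, expand $f$ as a power series in the $t_{\tau_i}$. Give the monomial $\prod_it_{\tau_i}^{m_i}$ the weight $(m_i/a_{\tau_i})_i$, and order the weights lexicographically. By lemmas \ref{versal} and \ref{chart}, $f$ is non-zero on some chart. Let $r=(r_i)$ be the smallest weight that occurs in $f$ on any chart, and suppose that it occurs for $h\theta_\tau$. Replacing $f$ by a power, we may assume that the $r_i$ are integers. Let $f_r$ be the coefficient of the monomial of weight $r$.

We claim that $f_r$ is divisible by $t_j^{a_jr_i}$ for each $j\notin\tau$ in the $i$th block. We may assume $a_j>0$ and work at a closed point where $t_j$ vanishes. Its image in $Z$ also lies on a chart of the type $\tau'$ obtained by replacing $\tau_i$ with $j$. On that chart, $f$ belongs to the ideal generated by the $\tau'$-monomials of weight at least $r$. By lemmas \ref{versal} and \ref{chart}, the same is true in the completion of the original chart. A term of $f_r$ with exponent $m$ in $t_j$ contributes a term of $f$ of $\tau'$-weight $(\dots,r_{i-1},m/a_j,r_{i+1},\dots)$. Hence $m\geq a_jr_i$, as claimed.

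By \eqref{hasse} there is thus a unique non-zero section $f'$ of $\omega^\kappa\otimes\bigotimes_i\omega_i^{-er_i}$ on $U_\tau$ such that
$$f\equiv f'\prod_ih_i^{r_i}$$
modulo the monomials of weight greater than $r$. Maps between versal families preserve this congruence. So the value of $f'$ at a closed point depends only on its image in $Z$, and $f'$ descends to $hD_\tau$.

Choose a component on which $f'\neq0$. We may assume that it is one of our representatives. The divisor of $f'$ has degree
$$\kappa\deg\omega-e\sum_ir_i\deg\omega_i\geq0.$$
By lemma \ref{degree}, all $r_i$ are $O(\kappa)$. The multiplicity of this divisor at any point is at most its degree, which is also $O(\kappa)$. So the term of weight $r$ of $f$ has order $O(\kappa)$ at the chosen point. The order of $f$ is no larger.
\end{proof}

\begin{lem}\label{count}
Let $X_0\leftarrow X_1\leftarrow\cdots$ be finite morphisms of quasi-projective $k$-schemes, and let $\cL$ be ample on $X_0$. Consider compatible points with values in a field $\Omega$, with residue fields $F_0\subset F_1\subset\dots\subset\Omega$. Suppose that $F_0$ has transcendence degree at least $n$. Suppose also that the image of $H^0(X_m,\cL^\kappa)$ in the fiber at the point has $k$-dimension at most $C\kappa^n$, for all $m$ and all $\kappa\geq1$. Then $\bigcup_mF_m$ is finitely generated, of transcendence degree $n$.
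\end{lem}
\begin{proof}
Choose sections $f_0,\dots,f_n$ of some $\cL^d$ whose ratios $f_i/f_0$ are algebraically independent in $F_0$. Suppose that $e$ elements of $F_m$ are linearly independent over the field generated by these ratios. Write them as $g_1/g_0,\dots,g_e/g_0$, with sections $g_i$ of some $\cL^{d'}$ on $X_m$. Multiplying $g_1,\dots,g_e$ by the monomials of degree $\kappa$ in the $f_i$ gives $e\binom{\kappa+n}n\leq C(d\kappa+d')^n$. Letting $\kappa$ grow, we find $e\leq n!\,Cd^n$, independently of $m$.
\end{proof}

Let $\theta$ be a family over a local base $\gS$. The generic fiber of $Y_\theta$ descends to a finitely generated extension of $k$ inside the fraction field of $\gS/p$. Let $G(\theta)\subset\GL(V_\ell A)$ be the neutral component of the Zariski closure of the resulting Galois image. It does not depend on the descent. If $\theta'$ is equivalent to a pull-back of $\theta$, then $G(\theta')\subset G(\theta)$, because $Y_\theta$ descends to a normal finitely generated subalgebra of $\gS/p$.

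\begin{cor}\label{upper}
For every family $\theta$ over a local base with center $I$, one has $G(\theta)\subset H_{\q_\ell}$.
\end{cor}
\begin{proof}
By lemma \ref{versal} it suffices to treat $\theta_0$. Let $K_m$ be generated by the image of $\Gamma$ and the principal congruence subgroup of level $\ell^{m+2}$. Every point of $Z$ has a versal family in $n$ variables. So vanishing to order greater than $C\kappa$ on $Z_0$ imposes $O(\kappa^n)$ linear conditions on $H^0(\A_{K_m},\omega^\kappa)$, uniformly in $m$. By proposition \ref{sturm} and lemma \ref{dimension}, we may apply lemma \ref{count} to the $\A_{K_m}$ and the fraction field of $R$. Over the resulting finitely generated field all level $K_m$ structures are rational. Hence the Galois image lies in $\bigcap_mK_m$. This is the closure of the image of $\Gamma$, and it lies in $H(\q_\ell)$.
\end{proof}

\subsection{Conclusions}

We now prove theorem \ref{main}(a). We take the data of lemma \ref{coxeter} with one block in each $\q$-simple factor, and no longer assume $n_i\geq2$.

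We first show that $G(\theta_0)\subset H_{\q_\ell}$ still holds. Suppose that the block of a $\q$-simple factor $H_1$ has a single $\sigma$-orbit $O$ of simple reflections, represented by $s_1$. Choose a totally real field $E$ of degree $f=|O|$ in which $p$ is inert. Replace $H_1$ by $\Res_{E/\q}H_{1,E}$, $A$ by $A\otimes\cO_E$, $\Lambda$ by $\Lambda\otimes\cO_E$, and $c$ and $x$ by their diagonal images.

The set $O$ becomes $O\times\z/f\z$, with $\sigma$ acting on both factors. Each orbit contains exactly one element $(s_1,j)$, so (i)--(iii) persist. An orbit meets each copy of $O$ only once, while a connected affine diagram has at least two nodes. So every new block has at least two orbits. After repeating this for the other factors, corollary \ref{upper} applies to the diagonal image of $\theta_0$. Over $\qbar_\ell$ the new Tate module is a sum of copies of $V_\ell A$, on each of which the new group acts through $H$. Hence $G(\theta_0)\subset H_{\q_\ell}$.

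For $\gamma\in\Ht(\q)\cap I$ the family $\gamma\theta_0$ has center $I$. By the Serre--Tate theorem, $\gamma$ lifts to a quasi-isogeny from $Y_{\theta_0}$ to $Y_{\gamma\theta_0}$. Therefore
$$\gamma G(\theta_0)\gamma^{-1}=G(\gamma\theta_0)\subset G(\theta_0).$$
These $\gamma$ are Zariski dense by weak approximation, so $G(\theta_0)$ is normal in $H_{\q_\ell}$.

Descend $Y_{\theta_0}$ to a normal finitely generated $\f_p$-subalgebra of $R$, large enough for the monodromy group to be connected. Let $Y$ be the generic fiber. The closed point of $R$ gives a fiber isogenous to $A$. The arithmetic monodromy is generated, up to finite index, by the geometric monodromy and the Frobenius of that point. So
$$G_{Y,\ell}^\circ=G(\theta_0)\cdot T_{A,\q_\ell}.$$
Specialization embeds $\End^0(Y)$ into $\End^0(A)$, and $\q_\ell\otimes\End^0(Y)$ is the centralizer of $G(\theta_0)$ in $\q_\ell\otimes\End^0(A)$. Thus $\Lie H\cap\End^0(Y)$ is an ideal, whose scalar extension is complementary to $\Lie G(\theta_0)$.

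Suppose that it contains a $\q$-simple ideal $\gh$. The elements $\xi\in\gh$ extend to quasi-endomorphisms over $R$. They act horizontally on $M[\frac1p]$, which means that $\theta_0^{-1}\xi\theta_0\in\gh\otimes W[[t]][\frac1p]$. These elements are fixed by $\Ad(b)\sigma$, and they span, because $\Ad\theta_0$ has determinant one on $\gh$. So at the generic point of $R$ the Newton cocharacter of $b$ is trivial on $\gh$. This contradicts lemma \ref{orbit} and (ii).

We conclude that $G(\theta_0)=H_{\q_\ell}$, and that $\End^0(Y)$ is the centralizer of $H$. As $Y_{\theta_0}$ does not depend on $\ell$, this proves (a) for the power $A^e$ introduced in lemma \ref{coxeter}. The centralizer contains the rational $e\times e$ matrices. An idempotent of rank one cuts out an Abelian variety of the type originally given.\qed

\section{Second implication}\label{second}

Let $Y$ and $S\neq\emptyset$ be as in theorem \ref{main}(b), and fix $\ell\in S$. Spread $Y$ out over a smooth variety over a finite field, of positive dimension, and pass to a cover on which the monodromy groups are connected. The geometric monodromy images are compact $\ell'$-adic Lie groups, so their Frattini subgroups are open. By Bertini's theorem there is therefore a curve with the same images for all $\ell'\in S$. Thus we may assume that $Y$ is an Abelian scheme over a smooth geometrically connected curve $X/\f_q$. We are free to enlarge $q$ and to replace $X$ by a curve dominating it.

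\subsection{On compatible systems}

We use the theorems of Lafforgue \cite[Th\'eor\`eme VII.6]{lafforgue} and Abe \cite{abe}. An irreducible lisse sheaf or overconvergent $F$-isocrystal on $X$ with determinant of finite order is pure of weight zero. Its Frobenius polynomials are defined over a number field, and their roots are units away from $p$. For every embedding of this field into some $\qbar_v$ it has a unique irreducible companion with the same polynomials. The companion is a lisse sheaf if $v\neq p$, and an overconvergent $F$-isocrystal if $v=p$.

The crystalline companion of $V_\ell Y$ is the dual of the first crystalline cohomology, which is semisimple by \cite{pal}. It follows that the Grothendieck semiring of the $\qbar_v$-linear Tannakian category generated by $Y$ is independent of $v$, and that $\Gal:=\Gal(\qbar/\q)$ acts on it. A connected reductive group is determined by its Grothendieck semiring, uniquely up to inner automorphisms \cite{KLV}. So all monodromy groups have a common based root datum with an action of $\Gal$; see also \cite{chin}, \cite{daddezio} and \cite{drinfeld}. The restriction of this action to a decomposition group at $v$ comes from the $\q_v$-structure of the category. By purity, complex conjugations act on the Dynkin diagram as $-w_0$.

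We write $V_\lambda$ for the irreducible object with highest weight $\lambda$, and $E_\lambda$ for the fixed field of the stabilizer of $\lambda$. By a \emph{weight of $Y$} we mean a highest weight of its Tate module. The simple factors $D_\lambda$ of $\End^0(Y)$ correspond to the Galois orbits of weights of $Y$. The center of $D_\lambda$ is $E_\lambda$, and its degree is the multiplicity of $V_\lambda$. For a connected component $i$ of the Dynkin diagram, $\lambda_i$ denotes the restriction of $\lambda$ to the corresponding simply connected simple group.

Let $\V$ be an irreducible lisse sheaf with algebraic Frobenius eigenvalues. For $\iota:\qbar\to\qbar_p$ let $\delta_\iota(\V)$ be the difference between the largest and the smallest generic slope of its crystalline companion. The slopes at all closed points lie between these two, by Grothendieck's specialization theorem.

\begin{lem}\label{width}
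Suppose that $\V$ has rank greater than one and connected monodromy group.
\begin{itemize}
\item[(i)] $\delta_\iota(\V)>0$ for some $\iota$.
\item[(ii)] If $\delta_\iota(\V)<1$ for some $\iota$, then $\V$ has finite local monodromy at infinity.
\end{itemize}
\end{lem}
\begin{proof}
If (i) fails, the Frobenius eigenvalues of $\End(\V)$ have absolute value one at all places. They are roots of unity of bounded degree, hence of bounded order. By Chebotarev's theorem the connected reductive monodromy group of $\End(\V)$ is trivial, so $\V$ has rank one.

For (ii) we follow \cite[1.10]{weil2}, and may assume that $X$ is affine. Let the slopes lie in $[a,a']$. By its Euler product, the $L$-function of $\V$ has no reciprocal zeros of slope less than $a$. As $H^0_c=H^2_c=0$, the slopes of $H^1_c$ are at least $a$. The inertia invariants at infinity embed into $H^1_c$, so their slopes are at least $a$ too. Dually, the coinvariants have slopes at most $a'$. After a finite cover the local monodromy is unipotent. A non-trivial Jordan block would force $a'-a\geq1$.
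\end{proof}

\subsection{On twists}

The next lemma rests on van Geemen's half twists \cite{geemen}. The use of special signatures for such purposes in characteristic $p$ goes back to \cite{habil}.

\begin{lem}\label{twist}
Let $B$ be an Abelian variety over a finitely generated field $F\supset\f_p$, with an action of a CM field $E$. For the places $w\mid p$ of $E$ let $d_w=-d_{\overline w}$ be rational numbers such that the slopes of the $w$-part of $B$ remain in $[-1,0]$ when $d_w$ is added. After a finite extension of $F$, and after replacing $E$ by a larger CM field $E'$ and $B$ by $B\otimes_EE'$, there is an Abelian variety $B'$ with $E$-action such that
$$V_\ell B'\otimes_EV_\ell C'\cong V_\ell B\otimes_EV_\ell C.$$
Here $C$ and $C'$ are defined over a finite field and have complex multiplication by $E$, and the slope of $C$ at $w$ exceeds that of $C'$ by $d_w$.
\end{lem}
\begin{proof}
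Enlarge $E$ so that $w\neq\overline w$ for all $w\mid p$, and so that $n_w=[E_w:\q_p]$ clears the denominators of $d_w$ and of the slopes. Identify an algebraic closure of $W(\Fbar)[\frac1p]$ with $\C$, where $\Fbar$ is an algebraic closure of $F$. From each pair $\{w,\overline w\}$ choose one place $w$, and number the $n_w$ embeddings $E\to\C$ which induce it.

Let $-s_{w,1},\dots,-s_{w,r}$ be the slopes at $w$, where $r$ is the rank of $B$ over $E$. Let $C_j$ be a polarized CM Abelian variety whose type contains exactly the first $n_ws_{w,j}$ embeddings above each chosen $w$. By the Shimura--Taniyama formula and the Dieudonn\'e--Manin classification, $B[p^\infty]$ is $E$-linearly isogenous over $\Fbar$ to the reduction of $\prod_jC_j[p^\infty]$. We can make the quasi-isogeny respect the polarizations by defining it at $\overline w$ through duality. The Serre--Tate theorem then lifts $B$, up to isogeny, to a polarized Abelian scheme $\tilde B$ with $E$-action over a finite extension $\cO$ of $W(\Fbar)$. Its Lie algebra is that of $\prod_jC_j$.

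Above a chosen $w$, the first $n_w\min_js_{w,j}$ embeddings occur in $\Lie\tilde B$ with the full multiplicity $r$. The last $n_w(1-\max_js_{w,j})$ do not occur. Choose CM types for $C$ and $C'$ which agree above $w$, with the following exceptions. If $d_w>0$, the first $n_wd_w$ embeddings belong only to the type of $C'$. If $d_w<0$, the last $n_w|d_w|$ belong only to the type of $C$. By the hypothesis on $d_w$, the polarizable Hodge structure
$$H_1(\tilde B)\otimes_EH_1(C)\otimes_EH_1(C')^{-1}$$
has type $\{(-1,0),(0,-1)\}$. So it belongs to an Abelian variety $\tilde B'$.

Hodge cycles on Abelian varieties are absolute \cite{hodge}. Hence the resulting isomorphism of Tate modules is Galois equivariant over a finitely generated field. After enlarging $\cO$, the N\'eron--Ogg--Shafarevich criterion shows that $\tilde B'$ has good reduction. The four Abelian schemes and the isomorphism then descend to a normal finitely generated subring of $\cO$ containing $\frac1\ell$. Reduction gives the lemma.
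\end{proof}

\subsection{On tensor factors}

We separate tensor factors by means of a partial Frobenius, an idea familiar from Drinfeld's shtukas.

\begin{prop}\label{factor}
Let $\lambda$ be a weight of $Y$ with $\lambda_i\neq0$. After replacing $X$ by a curve dominating it, there is an Abelian scheme over $X$ whose Tate module contains $V_{\lambda_i}$ over $X_k$.
\end{prop}
\begin{proof}
On a cover of $X$ the monodromy representation lifts to the product of the simply connected cover of the derived group with the connected center. Then $V_\lambda=\V_1\otimes\V_2$, where $\V_1=V_{\lambda_i}$ has weight zero. We may assume that $\V_2$ has rank greater than one. We have $\delta_\iota(\V_1)+\delta_\iota(\V_2)\leq1$ for all $\iota$. By lemma \ref{width}, both sheaves have finite local monodromy. So we may assume that $X$ is projective, and that the isotypic factor of $Y$ belonging to $\lambda$ has good reduction everywhere.

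Choose a CM field $E$ which contains the Frobenius traces of $\V_1$ and $\V_2$, splits $D_\lambda$, and has sufficiently large completions above $\ell$ and $p$. Then there is a polarized Abelian scheme $B$ with Rosati invariant $E$-action whose Tate module is $V_1\otimes V_2$ and whose $F$-isocrystal is $N_1\otimes N_2$. Here $V_a$ and $N_a$ are the companions of $\V_a$ with coefficients in $\q_\ell\otimes E$ and $\q_p\otimes E$. By Schur's lemma the Weil pairing is a tensor product of pairings on the two factors.

\emph{A $p$-divisible group on $X\times X$.} Choose $x_a,y_a\in\q_p\otimes E$ whose valuations at each place are the smallest and the largest generic slope of $N_a$. Start from any $\cO_E$-stable crystal $\Lambda'$ in $N_a$, and put, in the manner of \cite[2.6]{slope},
$$\Lambda''=\sum_{m\geq0}(x_a^{-1}\varphi)^m\Lambda',\qquad\Lambda_a=\bigcap_{m\geq0}(y_a^{-1}\varphi)^m\Lambda''.$$
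We take reflexive hulls on local lifts of $X$ throughout. A reflexive lattice is determined by its localization at $p$, and there the sum and the intersection stabilize, by the bounds on the slopes. The lifts are regular of dimension two, so $\Lambda_a$ is locally free. The span of $\varphi\Lambda_a$ lies between $y_a\Lambda_a$ and $x_a\Lambda_a$. Hence $\Lambda_1\boxtimes_{\cO_E}\Lambda_2$ is the dual of a Dieudonn\'e crystal on $X\times X$. By \cite{dejong} it defines a $p$-divisible group $\mathcal G$, and the two pairings define a quasi-polarization on it.

\emph{An Abelian scheme on two curves.} Let $\Delta_0$ be the diagonal, and let $\Delta_1=\{(\Fr x,x)\}$, where $\Fr$ is the $q$-Frobenius. These curves meet transversally in $X(\f_q)$. The canonical isomorphism $\Fr^*N_1\cong N_1$ shows that on both curves $\mathcal G$ is isogenous to $B[p^\infty]$, compatibly with the pairings. So we obtain Abelian schemes on $\Delta_0$ and $\Delta_1$ which are $p$-isogenous to $B$ and have $p$-divisible group $\mathcal G$. At $x\in X(\f_q)$ the two identifications differ by $\Fr_x\otimes1$.

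Call $x$ good if the product of an eigenvalue of $\Fr_x$ on $\V_1$ and an eigenvalue on $\V_2$ determines the first factor. At a good point $\Fr_x\otimes1$ is a polynomial over $E$ in the semisimple operator $\Fr_x\otimes\Fr_x$, the same polynomial in all realizations. So it is induced by an element $\gamma_x\in\End^0(B_x)^\times$, which preserves the polarization. At a bad point, the image of $\Fr_x$ lies in a fixed proper closed subset of the adjoint group, stable under conjugation. This subset has Haar measure zero. By Chebotarev's theorem the number $e$ of bad points is $o(q)$ as $q$ runs through its powers.

Let $X'$ be the blow-up of $(X\times X)_k$ in the bad points, and keep the notation $\Delta_0,\Delta_1$ for the strict transforms. If $\chi$ is the Euler characteristic of $X$, then
$$\Delta_0^2=\chi-e,\qquad\Delta_1^2=q\chi-e,\qquad\Delta_0\cdot\Delta_1=|X(\f_q)|-e.$$
Fix $q$ so large that $\Delta=(|\chi|+1)\Delta_0+\Delta_1$ has positive degree on both components.

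The finitely many $\gamma_x$ are units at almost all primes. At each remaining prime different from $p$, they lie in the compact image of $\pi_1(X)\times\pi_1(X)$ on the tensor product of the companions. After an isogeny of $B$ we may therefore assume that they are units away from $p$, and that $T_\ell B$ is stable under $\pi_1(X)\times\pi_1(X)$. This lattice defines a lisse sheaf $\mathcal T\subset V_1\boxtimes V_2$. Gluing along the $\gamma_x$ gives a polarized Abelian scheme on the nodal curve $\Delta_0\cup\Delta_1$, with $p$-divisible group $\mathcal G$ and Tate module $\mathcal T$. By the Serre--Tate theorem it extends, with a multiple of its polarization, to the formal completion $\hat X'$ along that curve.

\emph{Algebraization.} For every line bundle $\cL$ on $\hat X'$ we have $h^0(\hat X',\cL^\kappa)=O(\kappa^2)$. Indeed, $\cL^\kappa(-j\Delta)|_\Delta$ is an extension of a bounded number of line bundles on $\Delta_0$ or $\Delta_1$, of degrees at most $O(\kappa)-j$.

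Apply lemma \ref{count} to the quasi-projective $X'$-schemes which classify polarized Abelian schemes with an isomorphism from their $\ell^{m+2}$-torsion to $\mathcal T/\ell^{m+2}$. For $\Omega$ take the fraction field of a completed local ring of $\hat X'$. We obtain an Abelian variety with Tate module $\mathcal T$ over a finite extension of $k(X\times X)$. Spread it out, and restrict it to a curve dominating $X\times\{y\}$ for a general $y$. On this curve $V_2$ is geometrically constant, which proves the proposition.
\end{proof}

\subsection{Proof of theorem \ref{main}(b)}

\emph{Enlarging $Y$.} Let $\mu=\lambda_i\neq0$ be a self-dual component of a weight of $Y$. Take an isotypic factor containing $V_\mu$ of the Abelian scheme of proposition \ref{factor}. At each $p$-adic place of the center of its endomorphism algebra, its slopes are symmetric about their mean. So lemma \ref{twist} allows us to move all these means to $-\frac12$.

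Multiply $Y$ by those simple factors of the resulting varieties which it does not yet contain. The new weights restrict to Galois conjugates of the weights $\mu$, so the adjoint monodromy group does not change. We will construct $A$ as a product of factors corresponding to the isotypic factors of $Y$. The extra factors can then be dropped, and $H$ replaced by its image. We may therefore assume:
\begin{itemize}
\item[($*$)] Every non-zero self-dual component $\mu$ of a weight of $Y$ is the full restriction, to the simply connected cover of the derived group, of a weight of $Y$ whose mean slopes are all $-\frac12$.
\end{itemize}

\emph{Local forms.} Let $G^*$ be the quasi-split reductive $\q$-group with our based root datum. We define a class $t_v\in H^1(\q_v,G^{*ad})$ for every place $v$. For a prime $v\neq p$ it is the class of $G_{Y,v}$. For $v=\infty$ it is the class of the form with compact derived group. This form is inner, because complex conjugation acts as $-w_0$.

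For $v=p$ choose $x\in X(\f_q)$ with generic Newton polygon. Let $(N,\Phi)$ be the isocrystal of $Y_{x,k}$, and let $G_L\subset\GL(N)$ be the crystalline monodromy group. It is quasi-split, and $\Phi$ normalizes it. So $\Phi$ acts on it as an inner automorphism composed with the Frobenius of $G^*_{\q_p}$. Choose $b\in G^{sc}_L(L)$ such that $\Phi_0=b^{-1}\Phi$ stabilizes an alcove. Then $\Phi_0$ is basic, so it defines an inner form $J$ of $G^*_{\q_p}$ by \cite{isoc}. Let $t_p$ be its class.

An inner form with class $t$ acts on $V_\lambda$ through a central simple algebra $\gE_\lambda(t)$ of degree $\dim V_\lambda$, its Tits algebra \cite{titsalg}. For a global class the center is $E_\lambda$, and for a local class it is $\q_v\otimes E_\lambda$.

\emph{Weil numbers.} The arithmetic Frobenius at $x$ defines a rational point of the maximal torus quotient of $G^*$, which generates a Zariski dense subgroup. A power of it lifts to a rational point $\pi$ of the connected center. For a weight $\lambda$ of $Y$, the element $\lambda(\pi)\in E_\lambda$ is a Weil number whose slopes are the mean slopes of $V_\lambda$.

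Consider the Abelian varieties over $k$ with $E_\lambda$-action on which a power of $\lambda(\pi)$ is a Frobenius endomorphism. By Honda--Tate theory \cite{tate}, their algebras of $E_\lambda$-linear endomorphisms are exactly the central simple algebras in one Brauer class $\gf_\lambda$. Its invariant is $\frac12$ at real places and $0$ at finite places prime to $p$. At $w\mid p$ it is the class of the endomorphism algebra of an isoclinic $E_{\lambda,w}$-isocrystal of the given slope. We claim that for all places $w\mid v$ of $E_\lambda$,
\begin{equation}\label{brauer}
\inv_wD_\lambda+\inv_w\gE_\lambda(t_v)=\inv_w\gf_\lambda.
\end{equation}

For finite $v\neq p$, the tensor product of the two algebras is the full matrix algebra of the $w$-part of $V_vY$. For $v=p$ they act on $(N_w,\Phi_0)$ and commute. This isocrystal is isoclinic, and its slope is the mean slope of $\Phi$, because $b$ has determinant one. By dimension, the tensor product is its whole endomorphism algebra. Finally, let $w$ be real. Both algebras carry positive involutions of the first kind, and each is split exactly if its involution is orthogonal. The tensor product of these involutions is adjoint to the alternating Weil pairing. So exactly one of the two algebras is split. This proves \eqref{brauer}.

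\emph{A global form.} Let $C=\bigoplus_iC_i$ be the weight lattice modulo the root lattice, and write $\overline\lambda\in C$ for the class of a weight. By \cite[Theorem 1.2, Proposition 2.6]{kottwitz}, a local class $t_v$ defines a character of $C^{\Gal_v}$. For finite $v$ this is a bijection between classes and characters. A family of local classes, almost all trivial, comes from a global class if and only if the sum of the characters vanishes on $C^{\Gal}$.

The Tits algebra is the image under $\overline\lambda$ of the boundary of $t_v$ in the second cohomology of the center. So local duality gives, for a suitable sign convention,
\begin{equation}\label{titsinv}
\inv_w\gE_\lambda(t_v)=t_v\Big(\sum_{\lambda'\in O_w}\overline{\lambda'}\Big),
\end{equation}
where $O_w$ is the $\Gal_v$-orbit in $\Gal\cdot\lambda$ which corresponds to $w$.

Let $\Sigma$ be a finite set of places containing $S$, $p$, $\infty$ and all places above which some $D_\lambda$ ramifies. Let $\epsilon$ be the restriction of $\sum_{v\in\Sigma}t_v$ to $C^{\Gal}$. Both $D_\lambda$ and $\gf_\lambda$ satisfy the product formula. Hence \eqref{brauer} and \eqref{titsinv} show that $\epsilon$ kills the sum over the Galois orbit of any weight of $Y$.

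Let $\Theta_i$ be the group of diagram automorphisms through which the stabilizer of a component $i$ acts on it. Then $C^{\Gal}=\bigoplus C_i^{\Theta_i}$, with one $i$ from each Galois orbit. Let $\epsilon_i$ be the components of $\epsilon$. We claim that
\begin{equation}\label{harmless}
\epsilon_i\Big(\sum_{\mu'\in\Theta_i\mu}\overline{\mu'}\Big)=0\quad\text{if $\mu=\lambda_i$ for a weight $\lambda$ of $Y$.}
\end{equation}
If $\mu$ is not self-dual, then $\Theta_i=\{1,-w_0\}$, and the sum is zero in $C_i$. If $\mu\neq0$ is self-dual, take the weight $\lambda'$ provided by ($*$). A power of $\lambda'(\pi)$ is rational, so $\lambda'$ is Galois invariant on the connected center. Its Galois orbit is thus in bijection with that of $\mu$, and the previous paragraph gives \eqref{harmless}.

If $\epsilon_i\neq0$, then $\Theta_i$ is cyclic, because $C_i^{\Theta_i}=0$ for the full automorphism group of $D_4$. For each such $i$ choose a new unramified prime $v\notin\Sigma$ at which a Frobenius element stabilizes $i$ and generates $\Theta_i$. At this prime we replace $t_v$ by the class with character
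$$C^{\Gal_v}\longrightarrow C_i^{\Theta_i}\stackrel{-\epsilon_i}{\longrightarrow}\q/\z.$$
By \eqref{titsinv} and \eqref{harmless}, its Tits algebras are split for all weights of $Y$. At the remaining places outside $\Sigma$ we take the trivial class. The characters now add up to zero on $C^{\Gal}$. We obtain an inner form $G$ of $G^*$ over $\q$, with class $t_v$ at all $v\in\Sigma$. By \eqref{brauer}, its Tits algebras $\gE_\lambda$ satisfy
$$[\gE_\lambda\otimes_{E_\lambda}D_\lambda]=\gf_\lambda.$$

\emph{The admissible pair.} For each Galois orbit of weights of $Y$ we can therefore choose an Abelian variety $A_\lambda$ as above whose algebra of $E_\lambda$-linear endomorphisms is $\gE_\lambda\otimes D_\lambda$. Put $A=\prod A_\lambda$. The group $G$ embeds into $\prod\gE_\lambda^\times\subset\End^0(A)^\times$, and its connected center becomes $T_A$. Let $H$ be its derived group. Then $H(\r)$ is compact.

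For $v\in S$ we have $G_{\q_v}\cong G_{Y,v}$. The representations $V_vA$ and $V_vY$ have the same highest weights with the same multiplicities, so they are isomorphic over $\q_v$. The centralizer of $H$ in $\End^0(A)$ contains $\prod D_\lambda=\End^0(Y)$, and equality follows by comparing dimensions at $\ell$.

At each $w\mid p$, the isocrystals $N(A_\lambda)_w$ and $(N_w,\Phi_0)$ are isoclinic of the same slope and rank. By the Skolem--Noether theorem they are isomorphic compatibly with $\gE_\lambda$. This identifies $G_{\q_p}$ with $J$ and $b\varphi$ with $\Phi$, so (A1) holds. Finally, the Lie algebra of a $\q$-simple factor of $H$ corresponds to the sum of all conjugates of an irreducible object of rank greater than one. By lemma \ref{width}(i), $\Phi$ has a non-zero slope on it. This is (A2).\qed

\section{On two series of examples}\label{examples}

Let $\mathcal E$ be a supersingular elliptic curve over $k$. Then $D=\End^0(\mathcal E)$ is the quaternion algebra ramified at $p$ and $\infty$. In the constructions below $A$ is a power of $\mathcal E$, so $T_A=\g_m$. Condition (A1) then says that the weights of the Newton cocharacter $\nu$ lie in $[-\frac12,\frac12]$.

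\begin{proof}[Proof of corollary \ref{sym}]
Assume (i), and apply theorem \ref{main}(b). Consider a $\q_p$-simple factor in which $\nu\neq0$. It comes from a form of $\SL(2)$ over a field of degree $f\leq r$. A root space is an isocrystal of rank one over this field, so $|\langle\alpha,\nu\rangle|\geq\frac1f$. The extreme slopes on $\sy^d$ therefore differ by at least $\frac df$, whence $d\leq r$. If $d$ is even, $\sy^d$ is orthogonal, and the Weil pairing forces $m$ to be even.

Assume (ii). Choose a totally real field $E$ of degree $r$ with an unramified place $w\mid p$ of degree $d$. Let $Q$ be a totally definite quaternion algebra over $E$ which ramifies at $w$; for odd $d$ take $Q=D\otimes E$. The representation $\sy^d$ of its norm one group takes values in $\GL(d+1,E)$ if $d$ is even, and in $\GL(\frac{d+1}2,Q)$ if $d$ is odd. So the restriction of scalars of this group acts on $A=(\mathcal E\otimes\cO_E)^{m(d+1)/2}$ with the required Tate module.

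The group $Q_w^\times$ belongs to the basic class of $\GL(2,E_w)$ with Kottwitz invariant one. The class of $\operatorname{diag}(p,1)$ has the same invariant. It yields an element $b$ with $\langle\alpha,\nu\rangle=\frac1d$ at $w$, which we take to be trivial at the other places. The weights of $\nu$ on $\sy^d$ lie in $[-\frac12,\frac12]$, so theorem \ref{main}(a) applies.
\end{proof}

\begin{proof}[Proof of corollary \ref{exceptional}]
The smallest non-trivial representations have dimensions $7$, $26$, $27$, $56$ and $248$. The Tate module is symplectic, and among these groups only $E_7$ has irreducible symplectic representations. For the others, every irreducible constituent occurs together with a further copy of its dual. This gives the lower bounds.

For the converse we choose $\q$-forms which are compact at infinity. For $G_2$, $F_4$ and $E_8$ they are split at all primes, and the representation is defined over $\q$. For $E_6$ take the outer form, quasi-split at all primes, which belongs to an imaginary quadratic field $E\subset D$ in which $p$ is inert. It embeds into $\GL(27,E)$. For $E_7$ take the form which is non-split exactly at $p$ and $\infty$. Its Tits algebra is Brauer equivalent to $D$, so it embeds into $\GL(28,D)$. These forms exist by the criterion of \cite{kottwitz} used above, and they act on $\mathcal E^g$ for the asserted values of $g$.

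Let $\omega_i$ be a Galois invariant fundamental weight, and let $\mu$ be a coweight whose class is that of the inner form at $p$. By \cite{isoc}, the basic element with invariant $\mu$ in the $i$th maximal Levi subgroup yields an element $b\in\Ht(L)$ with
$$\nu=\frac{\langle\omega_i,\mu\rangle}{\langle\omega_i,\omega_i^\vee\rangle}\,\omega_i^\vee.$$
In Bourbaki's numbering, take $i$ as in the table below and $\mu=\alpha_i^\vee$, except that $\mu=\omega_7^\vee-2\alpha_4^\vee$ for $E_7$. Then $\langle\omega_i,\mu\rangle=1$, and we find:
$$\begin{array}{c|ccccc}
&G_2&F_4&E_6&E_7&E_8\\\hline
i&2&2&4&4&4\\
\langle\omega_i,\omega_i^\vee\rangle&2&6&6&12&30\\
\text{largest weight of }\nu\text{ on }N(A)&1/2&1/3&1/3&1/4&1/5
\end{array}$$
So all five pairs are admissible.
\end{proof}

\begin{rem}
The Abelian variety constructed in section \ref{first} specializes to one isogenous to $A$. Its ghost in the sense of \cite{cadoret} is therefore isogenous to the largest Abelian subvariety of $A$ on which a maximal torus of $H$ acts trivially. In corollary \ref{sym} this is supersingular of dimension $\frac{rm}2$ for even $d$, and zero for odd $d$. For $G_2$, $F_4$ and $E_8$ it is supersingular of dimension $1$, $2$ and $8$. For $E_6$ and $E_7$ it vanishes, although these varieties contradict Zarhin's conjecture as well.
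\end{rem}

\end{document}
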